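\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathfrak F}
\newcommand{\A}{\mathcal A}
\newcommand{\tW}{\widetilde W}
\newcommand{\ba}{\mathbf a}
\newcommand{\eps}{\varepsilon}

\title{A sharp Bernstein theorem for minima of anisotropic discontinuous functionals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We solve the Bernstein problem for the one-phase functionals $\int G(\nabla u)+Q\chi_{\{u>0\}}$ in the class of smooth, elliptic, $p$-homogeneous kernels $G$, where there is no Weiss monotonicity formula. In dimension at most three, a solution whose free boundary is an entire graph is a half-space solution. This holds for every kernel and every $1<p<\infty$, in particular for the $p$-Laplacian. More generally, a global minimizer in $\R^n$ that is monotone in $n-2$ independent directions is flat. Both results are sharp: for an explicit kernel on $\R^4$, with $p=2$, we construct a global minimizer whose free boundary is a smooth entire graph and is not a hyperplane.
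\end{abstract}

\section{Introduction}

Given $1<p<\infty$ and an open set $D\subset\R^n$, $n\ge2$, we consider nonnegative minimizers, with respect to compactly supported perturbations, of
\begin{equation}\label{funct}
 \F(u;D)=\int_D \Big(G(\nabla u)+\frac{p-1}{p}\chi_{\{u>0\}}\Big)dX .
\end{equation}
Any other positive constant in front of $\chi_{\{u>0\}}$ reduces to this one upon multiplying $u$ by a constant. The kernel is subject to two conditions:
\begin{itemize}
\item[(G1)] $G(t\xi)=t^pG(\xi)$ for $t\ge 0$ and $\xi\in\R^n$;
\item[(G2)] away from the origin, $G$ is smooth and $D^2G$ is positive definite.
\end{itemize}
The prototype is $G=|\xi|^p/p$. Put $\A=\nabla G$ and $\Phi=(pG)^{1/p}$. The Euler--Lagrange problem is
\begin{equation}\label{EL}
 \dv\A(\nabla u)=0\ \text{ in }\Omega(u):=\{u>0\},\qquad
 \Phi(\nabla u)=1\ \text{ on }\Gamma(u):=\partial\Omega(u)\cap D .
\end{equation}
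Its simplest solutions are the \emph{half-space solutions} $(\xi\cdot(X-X_0))^+$ with $\Phi(\xi)=1$. A minimizer in $\R^n$ is called \emph{global}. A constant is \emph{universal} if it depends only on $G$.

The Bernstein problem asks whether a solution of \eqref{EL} whose free boundary is a graph over all of $\R^{n-1}$ must be a half-space solution. Its local counterpart, which arises for jets, asks whether the free boundary of a monotone minimizer is smooth.

For the Dirichlet energy the theory starts with Alt and Caffarelli \cite{AC}. The formula of Weiss \cite{W} reduces regularity to the study of cones, which are flat up to dimension six \cite{CJK,JS,OAI} and can be singular in dimension seven \cite{DJ1}. De Silva and Jerison \cite{DJ2} proved a gradient bound for free boundary graphs. Engelstein, Fern\'andez-Real and Yu \cite{EFY} showed that entire graphs are flat up to the first dimension with a singular cone; see also \cite{WW}.

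Quasilinear kernels were treated in \cite{ACF}, the $p$-Laplacian in \cite{DP1}, and general homogeneous kernels by Leit\~ao and Teixeira \cite{LT}. For these problems the route through cones is not available. Full regularity for the $p$-Laplacian was obtained for restricted ranges of $p$ in \cite{DP2,P}, and regularity of Lipschitz free boundaries in \cite{LN}. Recently De Rosa, Neumayer and Yu \cite{DNY} proved that the singular set has dimension less than $n-2$, both for uniformly convex kernels and for the $p$-Laplacian. They also announce a singular minimizer in $\R^3$. As far as we know, the Bernstein problem for these kernels was open in $\R^3$, and no anisotropic counterexample was known.

In this paper we find the sharp dimension (Theorems \ref{t bern} and \ref{t ex}).
\begin{quote}\itshape
If $n\le3$, then for every $p$ and every $G$, a classical solution of \eqref{EL} in the epigraph of a continuous function on $\R^{n-1}$ is a half-space solution. If $n\ge4$, there are a kernel $G$, with $p=2$, and a global minimizer whose free boundary is a smooth entire graph and is not a hyperplane.
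\end{quote}
No growth, monotonicity or stability is assumed in the first statement. The two statements are the free boundary counterparts of the theorems of Simon \cite{S1} and of Mooney and Yang \cite{MY} on anisotropic minimal graphs. We do not decide whether minimizers for the $p$-Laplacian in $\R^3$ are smooth without a monotonicity assumption; the kernel of our example is strongly anisotropic.

Section \ref{S prel} collects the basic estimates. In Section \ref{S mono} we prove that a global minimizer which is monotone in $n-2$ independent directions is flat. We look at the set of boundary gradients of all possible counterexamples at once. A supporting hyperplane of this set produces a new invariant direction, and with $n-2$ invariant directions a sliding argument in the spirit of \cite{SV,CSV} applies. The proof needs neither homogeneous blow-downs nor unique continuation across critical points. The Bernstein theorem follows, and so does the smoothness of monotone free boundaries in $\R^3$.

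In Section \ref{S cone} we build a minimizing double cone $W$ in $\R^3$ for a kernel close to a crystalline one, as Morgan \cite{Mo} did for minimal cones. The existence of some singular minimizer in $\R^3$ is the result announced in \cite{DNY}. What we need is a quantitative property: every minimizer $u$ in $\R^3\times\R$ satisfies an inequality of the type
\[
 \int_{B_R}\frac{|u-W|^3}{|x|^2}\le \frac C{R^2}\int_{B_{2R}}|u-W|^3 ,
\]
which plays the role of Simon's non-concentration estimate \cite{S3}. In Section \ref{S lin} we classify the symmetric, monotone Jacobi fields of at most linear growth on $W$.

The last section contains the example. As in \cite{BDG,Mi,S2}, it is asymptotic to a cylinder over a cone. Those constructions use that the two sides of the cone play the same role, which is not the case for the two phases here. We use instead a blow-up of an elliptic regularization (cf.\ \cite{I}), at a center and scale where $(u-W)^+$ and $(u-W)^-$ balance.

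\section{Barriers and flat free boundaries}\label{S prel}

Weak solutions of $\dv\A(\nabla u)=0$ are called $G$-harmonic. They satisfy the Harnack inequality, the weak comparison principle and interior $C^{1,\alpha}$ estimates. They are smooth where $\nabla u\ne0$, and there each derivative $\partial_eu$ solves $\dv(D^2G(\nabla u)\nabla\partial_eu)=0$. The strong comparison principle and the Hopf lemma hold when one of the two functions compared is smooth with nonzero gradient. We use the following standard properties of minimizers.
\begin{itemize}
\item[(M1)] A minimizer $u$ is $G$-subharmonic and locally Lipschitz, and it is $G$-harmonic in $\Omega(u)$. In the interior, $c\dist(\cdot,\Gamma(u))\le u\le C\dist(\cdot,\Gamma(u))$ in $\Omega(u)$, and $\sup_{B_r(X)}u\ge cr$ for $X\in\overline{\Omega(u)}$, with universal constants.
\item[(M2)] A locally bounded sequence of minimizers subconverges to a minimizer, locally uniformly and in $C^1_{\rm loc}$ of its positivity set. The free boundaries converge locally in Hausdorff distance, and the positivity sets locally in measure.
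\end{itemize}
See \cite{AC,DP1} and \cite[Sections 2--4]{LT}. The last paper assumes $2\le p<n$, but for kernels independent of $X$ these proofs work for all $p>1$. A global minimizer with no free boundary is constant. We also use the identity
\begin{equation}\label{lattice}
 \F(\max(u,v))+\F(\min(u,v))=\F(u)+\F(v).
\end{equation}

\begin{lemma}\label{l visc}
Let $u\ge0$ be continuous and $\varphi$ smooth near $X_0$, with $u(X_0)=\varphi(X_0)=0$ and $\nabla\varphi(X_0)\ne0$.
\begin{itemize}
\item[(a)] If $u$ minimizes among competitors below it, $X_0\in\overline{\Omega(u)}$ and $u\le\varphi^+$, then $\Phi(\nabla\varphi(X_0))\ge1$.
\item[(b)] If $u$ minimizes among competitors above it and $u\ge\varphi$, then $\Phi(\nabla\varphi(X_0))\le1$.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose (a) fails. For small $\theta$ and large $M$, the function $\tilde\varphi=(1+\theta)\varphi-M\varphi^2+|X-X_0|^2$ satisfies, near $X_0$,
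\[
 \dv V<0,\quad \kappa>0,\qquad\text{where } V=\A(\nabla\tilde\varphi),\quad \kappa=\tfrac{p-1}p(1-\Phi(\nabla\tilde\varphi)^p).
\]
For small $\theta'>0$, $w=\min(u,(\tilde\varphi-\theta')^+)$ is a nontrivial local perturbation of $u$. By convexity, the integrand of $\F(v)$ is at least $V\cdot\nabla v+\kappa\chi_{\{v>0\}}$, with equality for $v=w$ on $\{w\ne u\}$. Hence
\[
 \F(u)-\F(w)\ge\int (w-u)\dv V+\kappa(\chi_{\{u>0\}}-\chi_{\{w>0\}})>0,
\]
a contradiction. For (b) use $\tilde\varphi=(1-\theta)\varphi+M\varphi^2-|X-X_0|^2$ and $w=\max(u,\tilde\varphi+\theta')$.
\end{proof}

For $X_0\in\Gamma(u)$ define the flatness
\[
 \vartheta(u;X_0,r)=r^{-1}\min_{\Phi(\xi)=1}\|u-(\xi\cdot(X-X_0))^+\|_{L^\infty(B_r(X_0))}.
\]

\begin{proposition}\label{p flat}
There is a universal $\eps_0>0$ with the following property. Let $u$ be a minimizer in $B_r(X_0)$ with $\vartheta(u;X_0,r)\le\eps_0$. Then in $B_{r/2}(X_0)$ the set $\Gamma(u)$ is a smooth graph with $\Omega(u)$ on one side, and $u$ is smooth up to $\Gamma(u)$, with $\nabla u\neq0$ and $|D^ku|\le C_kr^{1-k}$ for $k\ge1$.
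\end{proposition}

\begin{proof}
This is De Silva's theorem \cite{DS}, whose proof applies for the following reasons. By (M1), flatness traps $u$ between two nearby translates of $(\xi\cdot X)^+$. Choose linear coordinates in which $D^2G(\xi)=(p-1)I$ and $\xi=e_n$; then $\A(e_n)=e_n$. In \cite{DS}, the solution is compared only with functions $\varphi=X_n+\eps P$, where $P$ is bounded in $C^2$. For these,
\[
 \dv\A(\nabla\varphi)=(p-1)\eps\Delta P+O(\eps^2),\qquad \Phi(\nabla\varphi)=1+\eps\partial_nP+O(\eps^2).
\]
Errors of order $\eps^2$ are allowed there, and Lemma \ref{l visc} gives the comparison on the free boundary. The other ingredient is the interior Harnack inequality for $u-X_n-\text{const}$ at a definite distance from $\Gamma(u)$. It holds because there $\nabla u$ is close to $e_n$, by the $C^{1,\alpha}$ estimate. Thus $u$ and $\Gamma(u)$ are $C^{1,\alpha}$, and the hodograph transform \cite{KN} gives the higher estimates.
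\end{proof}

We call $X_0$ \emph{regular} if the hypothesis holds for some $r$. Near a regular point of the limit, the convergence in (M2) is smooth. A global minimizer with $\vartheta(u;X_0,r)\le\eps_0$ for arbitrarily large $r$ is a half-space solution.

A \emph{sheet} of $u$ is a connected component of $\{X\in\Omega(u):\nabla u(X)\ne0\}$. Each regular point lies on the boundary of exactly one sheet.

\begin{lemma}\label{l linear}
If a global minimizer $u$ has constant gradient on a sheet, then it is a half-space solution.
\end{lemma}

\begin{proof}
The sheet is then a component of $\Omega(u)$. After a translation it is $\{\xi\cdot X>0\}$, and $u=\xi\cdot X$ there. Let $\lambda$ be the supremum of $u/|\xi\cdot X|$ on the opposite half-space, and suppose $\lambda>0$. Take a maximizing sequence and rescale about its projections on $\{\xi\cdot X=0\}$. We get a global minimizer $U$ that equals $\xi\cdot X$ on one side and is touched from above by $\lambda|\xi\cdot X|$ at an interior point of the other. By strong comparison, $U=(\xi\cdot X)^++\lambda(\xi\cdot X)^-$. A minimizer that is positive almost everywhere minimizes $\int G$, so $U$ is $G$-harmonic, contrary to the Harnack inequality. Hence $\lambda=0$, and $\Phi(\xi)=1$ by Lemma \ref{l visc}.
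\end{proof}

\section{Monotone minimizers and the Bernstein theorem}\label{S mono}

We start with a maximum principle on sheets which ignores the singular part of the free boundary.

\begin{lemma}\label{l max}
Let $\Sigma$ be a sheet of a global minimizer $u$, let $e\in\R^n$, and suppose $\mu=\sup_\Sigma\partial_eu>0$. Then there are regular points of $\partial\Sigma$ at which $\partial_eu$ is arbitrarily close to $\mu$.
\end{lemma}

\begin{proof}
Take $X_j\in\Sigma$ with $\partial_eu(X_j)\to\mu$, and let $d_j=\dist(X_j,\Gamma(u))$. The functions $u_j=u(X_j+d_j\,\cdot)/d_j$ subconverge to a global minimizer $U$ with $U(0)>0$ and $\partial_eU(0)=\mu$. Let $\Sigma'$ be the sheet of $U$ containing $0$. Each compact subset of $\Sigma'$ lies in the rescaled $\Sigma$ for large $j$. Thus $\partial_eU\le\mu$ in $\Sigma'$, and $\partial_eU\equiv\mu$ there by the strong maximum principle. In particular $\Sigma'$ is a component of $\Omega(U)$.

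The map $X\mapsto X-U(X)e/\mu$ sends a small disc through $0$, transversal to $e$, onto a smooth hypersurface contained in $\Gamma(U)$. On one side, $U$ is smooth up to this hypersurface. A blow-up at one of its points $Z$ is therefore linear on a half-space, and $Z$ is regular by Lemma \ref{l linear}. By smooth convergence, $u_j$ has regular points $Z_j\to Z$ on the boundary of the rescaled $\Sigma$, and $\partial_eu_j(Z_j)\to\mu$.
\end{proof}

\begin{lemma}\label{l plane}
Let $\Sigma$ be a sheet of a global minimizer $u$. If $\partial_eu=0$ in $\Sigma$ for all $e$ in a subspace $S$ of dimension $n-2$, then $u$ is a half-space solution.
\end{lemma}

\begin{proof}
Both $u$ and $\nabla u$ are constant along $S$ in $\Sigma$, so $\Sigma+S=\Sigma$. By Lemma \ref{l linear} it suffices to show that $D^2u=0$ in $\Sigma$. Suppose $D^2u(X_0)\ne0$. By the equation, $D^2u(X_0)$ is not a multiple of $\nabla u\otimes\nabla u$. So there is a unit vector $\tau$ with $\partial_\tau u(X_0)=0$ and $\nabla\partial_\tau u(X_0)\ne0$. In a small ball $B\Subset\Sigma$ centered at $X_0$, the function $g=(-\partial_\tau u)^+$ is not $C^1$, hence does not solve the linearized equation. With $\ba=D^2G(\nabla u)$, there is thus $\phi\in C_c^\infty(B)$ such that
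\[
 \int_B \ba\nabla g\cdot\nabla\phi+\tfrac12\ba\nabla\phi\cdot\nabla\phi=-c<0 .
\]
Choose $k\ge c'R^{n-2}$ disjoint translates of $B$ by vectors of $S\cap B_R$. Choose a cutoff $\zeta$, equal to $1$ near them, with $\int|\nabla\zeta|^2=o(R^{n-2})$ as $R\to\infty$. A slowly varying logarithmic cutoff in $S^\perp$ times a standard cutoff in $S$ will do.

Let $u^\pm=u\circ(\mathrm{id}\pm\eps\zeta\tau)^{-1}$. After a change of variables the terms of first order in $\eps$ cancel. Since $\nabla u$ is bounded, (G1) and (G2) give
\[
 \F(u^+)+\F(u^-)-2\F(u)\le C\eps^2\int|\nabla\zeta|^2 .
\]
By minimality and \eqref{lattice}, $w=\max(u,u^+)$ satisfies $\F(w)\le\F(u)+C\eps^2\int|\nabla\zeta|^2$. In $B$, the gradient of $(w-u)/\eps$ converges boundedly almost everywhere to $\nabla g$ as $\eps\to0$. Hence adding $\eps\phi$ to $w$ lowers the energy by $c\eps^2+o(\eps^2)$. Doing this in all $k$ balls and using minimality again, we get $ck\le C\int|\nabla\zeta|^2$. This is false for large $R$.
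\end{proof}

We can now prove the main rigidity result.

\begin{theorem}\label{t mono}
Let $u$ be a global minimizer in $\R^n$ with $\Gamma(u)\ne\emptyset$. If $u$ is nondecreasing in $n-2$ linearly independent directions, then $u$ is a half-space solution.
\end{theorem}

\begin{proof}
Call the directions $v_1,\dots,v_{n-2}$. Let $\mathscr M$ be the set of all counterexamples with these directions, and suppose it is nonempty. For a subspace $S$, let $\mathcal N(S)$ be the set of vectors $\nabla u(X)$, where $u\in\mathscr M$ and $X$ is a regular point on whose sheet $\partial_eu\equiv0$ for all $e\in S$. By Lemma \ref{l max}, $\mathcal N(\{0\})\ne\emptyset$.

Each $\mathcal N(S)$ is compact. Indeed, for $u$ and $X$ as above, $\vartheta(u;X,r)$ is continuous in $r$, tends to $0$ as $r\to0$, and exceeds $\eps_0$ for large $r$. After translating and rescaling we may assume that $X=0$ and $\vartheta(u;0,1)=\eps_0$. A limit of such functions has the same flatness. So it belongs to $\mathscr M$ and is regular at $0$, and the gradients at $0$ converge. The invariance along $S$ passes to the sheet of the limit.

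Let $S$ have maximal dimension among the subspaces with $\mathcal N(S)\neq\emptyset$. By Lemma \ref{l plane}, $\dim S<n-2$. So some $v=v_i$ is not in $S$, and there is $v'\notin S+\R v$. Put $e_\theta=\cos\theta\,v+\sin\theta\,v'$. The continuous function $\theta\mapsto\min_{\mathcal N(S)}e_\theta\cdot\xi$ is nonnegative at $0$ and nonpositive at $\pi$. Hence there is $e\notin S$ with
\[
 \min_{\xi\in\mathcal N(S)}e\cdot\xi=0 .
\]
Let the minimum be attained by $u$ at the regular point $X$, with sheet $\Sigma$. The gradients at all regular points of $\partial\Sigma$ belong to $\mathcal N(S)$. So Lemma \ref{l max}, applied to $-e$, shows that $\partial_eu\ge0$ in $\Sigma$. Also $\partial_eu(X)=0$, so $e$ is tangent to $\Gamma(u)$ at $X$. Differentiating the free boundary condition along $e$ gives $\A(\nabla u)\cdot\nabla\partial_eu=0$ at $X$. As $\A(\nabla u)$ is transversal to $\Gamma(u)$, the Hopf lemma gives $\partial_eu\equiv0$ in $\Sigma$. Thus $\mathcal N(S+\R e)\ne\emptyset$, which contradicts the choice of $S$.
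\end{proof}

Applying the theorem to blow-ups, we obtain its local form.

\begin{corollary}\label{c local}
If a minimizer in an open subset of $\R^n$ is nondecreasing in $n-2$ linearly independent directions, then its free boundary is smooth. In $\R^3$ one direction suffices.
\end{corollary}

In the next statement, a classical solution is a function $u\in C^1(\overline\Omega)$ that is positive in a smooth domain $\Omega$, vanishes outside it, and satisfies \eqref{EL}.

\begin{theorem}\label{t bern}
Let $u$ be a classical solution in $\Omega=\{X_n>g(X')\}$, where $g$ is continuous on $\R^{n-1}$. Then $u$ is a global minimizer and is nondecreasing in $X_n$. If $n\le3$, it is a half-space solution.
\end{theorem}

\begin{proof}
The Harnack inequality, a Hopf barrier and the boundary condition give $u\le C\dist(\cdot,\partial\Omega)$. So $u$ is Lipschitz. Suppose $\inf_\Omega\partial_nu=-\mu<0$. Rescale about a minimizing sequence by the distance to $\partial\Omega$. Since $\Omega$ is an epigraph, the limit $U\ge0$ is $G$-harmonic in a neighborhood of the ray $\{te_n:t\ge0\}$. Also $\partial_nU\ge-\mu$, with equality at $0$. By the strong maximum principle, equality holds along the whole ray. Then $U$ becomes negative, which is absurd. Thus $\partial_nu\ge0$.

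Let $v$ minimize $\F$ in a ball $B$ with boundary values $u$; it is continuous in $\overline B$. We show that $v=u$ by sliding the functions $u_t=u(\cdot+te_n)$, whose positivity sets are $\Omega_t=\Omega-te_n$.

Let $T$ be the least $t\ge0$ with $\Omega(v)\subset\Omega_t$. Weak comparison in $\Omega(v)$ gives $v\le u_T$. If $T>0$, the compact set $P=\overline{\Omega(v)}\cap\partial\Omega_T$ is nonempty, and $u=0$ near it. There $v$, extended by zero outside $B$, minimizes among competitors below it. By strong comparison and the Hopf lemma, near a point of $P$ either $v\equiv u_T$ or $v\le(1-\theta)u_T$ for some $\theta>0$. Lemma \ref{l visc}(a) excludes the second case. So $P$ is open and closed in the connected unbounded set $\partial\Omega_T$, which is impossible. Hence $v\le u$.

Next let $T$ be the least $t\ge0$ with $\Omega_{-t}\cap B\subset\Omega(v)$, so that $v\ge u_{-T}$. If $T>0$, the set $\partial\Omega_{-T}\cap\overline B\cap\{v=0\}$ is nonempty. It is contained in $B$, because $u>0$ on it. The same argument with Lemma \ref{l visc}(b) gives a contradiction. So $v=u$, and Theorem \ref{t mono} gives the last assertion.
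\end{proof}

\section{A minimizing cone and a non-concentration estimate}\label{S cone}

From now on $p=2$. Points of $\R^4$ are written $X=(x,y)$, where $x=(x',z)\in\R^2\times\R$ and $y\in\R$. We put $\rho=|x'|$ and $t=z/\rho$, and call $\{x=0\}$ the \emph{axis}. Functions of $x$ are also regarded as functions on $\R^4$. For a small $\delta>0$, the kernel, both on $\R^3$ and on $\R^4$, is
\begin{equation}\label{kernel}
 G(\xi)=\tfrac12N(|\xi|^2-\xi_3^2,\,\xi_3^2),\qquad
 N(A,B)=\tfrac12\Big(A+B+\sqrt{(A-B)^2+4\delta^2AB}\Big).
\end{equation}
On the closed quadrant, $N$ is convex and one-homogeneous, and it is analytic away from $0$. Its partial derivatives $N_1,N_2$ lie in $[\delta^2,1]$. If they are evaluated at the point corresponding to some $\bar\xi\neq0$, then
\begin{equation}\label{minor}
 G(\xi)\ge\tfrac12N_1(|\xi|^2-\xi_3^2)+\tfrac12N_2\xi_3^2\quad\text{for all }\xi,\quad\text{with equality at }\xi=\bar\xi .
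\end{equation}
So (G1) and (G2) hold, $G\in C^{1,1}$, and the equation is uniformly elliptic. As $\delta\to0$, $N$ tends to $\max(A,B)$, and the cone constructed next is close to $(\rho-|z|)^+$.

\begin{lemma}\label{l cone}
Given $0<\eps<1/20$, the following holds for all small $\delta$. There are $t_0\in[\frac34,\frac54]$ and a one-homogeneous solution $W$ of \eqref{EL} in $\R^3\setminus\{0\}$, with positivity set $\Omega_0=\{|z|<t_0\rho\}$. It is even in $z$ and smooth in $\overline{\Omega_0}\setminus\{0\}$. For $0\le t\le t_0$,
\[
 W=a\rho-bz,\qquad\nabla W=ae_\rho-be_z,\qquad\A(\nabla W)=s(\alpha e_\rho-\beta e_z),\qquad s=\Phi(\nabla W),
\]
where $a,b,\alpha,\beta,s$ are nonnegative functions of $t$. With $\ell=W/(a\rho)$, and $N_i$ evaluated at $\nabla W$,
\begin{gather*}
 0\le1-s\le5\eps\ell,\qquad \alpha_0:=\alpha(t_0)\le\eps,\qquad s'(t_0)=\frac{\alpha_0}{t_0\alpha_0+\beta(t_0)},\qquad \tfrac12\le a\le1,\qquad b\le2,\\
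 N_1\ge\ell,\qquad N_2\ge t/2,\qquad \ell\ge\tfrac14\ \text{ if }t\le\tfrac12,\qquad b\ge\tfrac14\ \text{ if }t\ge\tfrac14 .
\end{gather*}
\end{lemma}

\begin{proof}
Let $F(m)=N(1,m^2)^{1/2}$. This function is even and smooth, with $F''>0$ and $F\ge\max(1,|m|)$, and it tends to $\max(1,|m|)$ as $\delta\to0$. With $m=b/a$ we have
\[
 s=aF,\qquad \beta=F'=mN_2/F,\qquad \alpha=F-mF'=N_1/F,\qquad \ell=1-tm .
\]
Put $\omega=t\alpha+\beta$. The formula for $\nabla W$ amounts to $da=t\,db$, and the equation to $s\alpha\,dt=t\,d(s\alpha)+d(s\beta)$. These relations read
\begin{equation}\label{ode1}
 d\log s=\frac{\omega}{\ell F}\,dm,\qquad dt=\frac\ell\alpha\,d\beta+\frac{\omega^2}{\alpha\ell F}\,dm ,
\end{equation}
that is,
\begin{equation}\label{ode2}
 m'=\frac{\alpha\ell F}{\ell^2FF''+\omega^2},\qquad (\log s)'=\frac{\alpha\omega}{\ell^2FF''+\omega^2}.
\end{equation}
The denominator never vanishes. The solution with $m(0)=0$ is odd, and it increases until $\ell$ vanishes, at a finite $t_0$. We normalize $s(t_0)=1$. This defines $W$ and gives the formula for $s'(t_0)$. From \eqref{ode1} and $d\alpha=-m\,d\beta$,
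\begin{equation}\label{ode3}
 d\Big(\frac\ell\alpha\Big)=-\frac1\alpha\Big(t+\frac{m\omega^2}{\alpha\ell F}\Big)dm .
\end{equation}
Hence $\ell\le\alpha\le N_1$.

Let $I=[0,t_1]$ be the maximal interval on which $\alpha\ge\eps$ and $\ell\ge\eps/2$. We write $o(1)$ for quantities that tend to $0$ with $\delta$. Since $F$ is convex, $(\alpha,\beta)\to(1,0)$ for fixed $0\le m<1$, and $\alpha\to0$ for fixed $m>1$. So $m\le1+o(1)$ on $I$, and
\[
 \int_I\beta\,dm=F(m(t_1))-1=o(1).
\]
On $I$ we have $dt\le d\beta+2\eps^{-2}(t+\beta)^2dm$. As long as $t\le2$, Gronwall's lemma gives $t\le C_\eps\beta$, and then $t\le\beta+C_\eps\int\beta^2dm\le(1+o(1))\beta$. Since $\beta<1$, this holds on all of $I$. By \eqref{ode1} and \eqref{ode3}, the variations of $\log s$ and of $\ell/\alpha$ on $I$ are at most $C_\eps\int_I\beta\,dm=o(1)$. Therefore
\[
 \alpha(t_1)=\eps,\qquad m(t_1)=1+o(1),\qquad t_1=1-\eps+o(1),\qquad \beta(t_1)=1-\eps+o(1).
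\]
On $[t_1,t_0]$ we get $t\le1+o(1)$, $m\le1/t_1\le1+2\eps$, and $(\log s)'\le\alpha/\omega\le2\eps$. As $\ell\ge m(t_0-t)$, it follows that $1-s\le4\eps\ell$ there. On $I$, $1-s\le o(1)+4\eps\ell(t_1)\le5\eps\ell$. Finally, $N_2\ge\beta\ge t/2$ throughout, which forces $m\ge\frac12$ for $t\ge\frac14$. The remaining bounds follow from $a=s/F$ and $b=am$.
\end{proof}

Let $K=\R^3\setminus\Omega_0$, and let the subscript $0$ denote values at $t_0$. Define $\tW=W$ and $V=\A(\nabla W)$ in $\Omega_0$, and
\[
 \tW=a_0\rho-b_0|z|,\qquad V=\alpha_0\frac{t_0\rho}{|z|}\,e_\rho-\beta_0\operatorname{sgn}(z)\,e_z\qquad\text{in }K .
\]
Then $\tW$ is Lipschitz, nonincreasing in $|z|$, and $W=\tW^+$. The field $V$ is continuous away from $0$, and
\begin{equation}\label{divV}
 \dv V=2\alpha_0t_0|z|^{-1}\chi_K .
\end{equation}
With $N_i$ evaluated at $\nabla\tW$, put
\[
 \kappa=\tfrac12(1-s^2)\chi_{\Omega_0},\qquad \mathcal Q(\xi)=N_1(\xi_1^2+\xi_2^2)\chi_{\Omega_0}+N_2\xi_3^2 .
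\]
In the rest of this section $c$ and $C$ are absolute constants, and $C_\delta$ may depend on $\delta$. We have $0\le\kappa\le C\eps W/|x|$. For every $\xi$,
\begin{align}
 G(\xi)+\tfrac12&\ge V\cdot\xi+\kappa+\tfrac12\mathcal Q(\xi-\nabla\tW),\label{low}\\
 G(\xi)+\tfrac12&\le V\cdot\xi+\kappa+C_\delta|\xi-\nabla\tW|^2+C\eps\,|\tW||x|^{-1}\chi_K .\label{up}
\end{align}
Inequality \eqref{low} follows from \eqref{minor} by completing squares; in $K$ one also uses $|(V_1,V_2)|\le\alpha_0=N_1a_0$. Inequality \eqref{up} is Taylor's formula, since $|\A(\nabla\tW)-V|=\alpha_0|\tW|/(b_0|z|)\le\eps$ in $K$.

We also need the vector field
\[
 Z=12\,\big(\tfrac12-|t|\big)^+\frac{x}{\rho^2}-\frac{z\,e_z}{16z^2+\rho^2}.
\]
Its divergence is $12(\frac12-|t|)^+\rho^{-2}+(16z^2-\rho^2)(16z^2+\rho^2)^{-2}$. Treating $|t|\le\frac13$ and $|t|\ge\frac13$ separately and using Lemma \ref{l cone}, we find
\begin{equation}\label{Z}
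 \dv Z\ge\frac c{|x|^2},\qquad Z\cdot\nabla\tW\ge\frac c{|x|},\qquad |Z\cdot\xi|^2\le\frac{C\mathcal Q(\xi)}{|x|^2}.
\end{equation}

The deviations of a function $u\ge0$ above and below the cone are measured by
\[
 f_+=(u-\tW)^+\chi_{\{u>0\}},\qquad f_-=(W-u)^+ .
\]
Note that $|u-W|\le f_++f_-$.

\begin{proposition}\label{p nc}
If $\eps$ is a sufficiently small absolute constant, the following hold.
\begin{itemize}
\item[(a)] Every minimizer $u$ in $B_{2R}\subset\R^4$ satisfies
\[
 \int_{B_R}\frac{f_\pm^3}{|x|^2}\le\frac{C_\delta}{R^2}\int_{B_{2R}}f_\pm^3 .
\]
\item[(b)] Let $u\ge0$ be a locally bounded function in $H^1_{\rm loc}(\R^3)$ that equals $W$ outside a compact set. If $u$ minimizes among the functions lying between $u$ and $W$, then $u=W$. In particular, $W$ is the only minimizer in any ball with its own boundary values.
\end{itemize}
\end{proposition}

\begin{proof}
Let $f$ be $f_+$ or $f_-$. Let $0\le\zeta\le1$ be a cutoff in case (a), and $\zeta=1$ in case (b). Write $\xi_u=\nabla u-\nabla\tW$. The gap between the free boundaries is $\mathcal G=\{u>0\}\cap K$ for $f_+$, and $\mathcal G=\{u=0\}\cap\Omega_0$ for $f_-$.

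For $k>0$ put $\varphi=k\zeta^{-3}$ and $A_k=\{f>\varphi\}$. Let $w=u$ outside $A_k$. On $A_k$ let $w=(\tW+\varphi)^+$ for $f_+$, and $w=W-\varphi$ for $f_-$. Then $\F(u)\le\F(w)$. Apply \eqref{low} to $u$ where $u>0$, and \eqref{up} to $w$ where $w>0$, and integrate $V\cdot\nabla(w-u)$ by parts.

For $f_+$, the terms with $\kappa$ cancel. The errors from \eqref{divV} and \eqref{up} are supported in $\mathcal G$, where they are at most $C\eps(u+|\tW|)/|x|=C\eps f/|x|$. For $f_-$, we have $A_k\subset\Omega_0$, and the only error is $\kappa\le C\eps f/|x|$ on $\mathcal G$. In both cases
\[
 \int_{A_k\cap\{u>0\}}\mathcal Q(\xi_u)\le C_\delta\int_{A_k}|\nabla\varphi|^2+C\eps\int_{A_k\cap\mathcal G}\frac f{|x|}.
\]
On $A_k$ we have $|\nabla\varphi|\le3f|\nabla\zeta|/\zeta$. Integration in $k$ gives
\begin{equation}\label{nc1}
 \int_{\{u>0\}}\zeta^3f\,\mathcal Q(\xi_u)\le C_\delta\int f^3|\nabla\zeta|^2+C\eps\int_{\mathcal G}\zeta^3\frac{f^2}{|x|}.
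\end{equation}

Next let $\Theta=(u-\tW)^2(u-W)^+$ for $f_+$, and $\Theta=f^3$ for $f_-$. Outside $\mathcal G$, $\Theta=f^3$. On $\mathcal G$, $\Theta=f^2u$ in the first case and $\Theta=W^3$ in the second. Differentiating and using \eqref{Z},
\[
 Z\cdot\nabla\Theta\ge c\frac{f^2}{|x|}\chi_{\mathcal G}-3f^2|Z\cdot\xi_u|\chi_{\{u>0\}},\qquad
 \Theta\le f^3\le\Theta+C|x|f^2\chi_{\mathcal G}.
\]
The identity $\int\dv(\zeta^3\Theta Z)=0$, together with \eqref{Z} and Young's inequality, now yields
\begin{equation}\label{nc2}
 \int\zeta^3\frac{f^3}{|x|^2}+\int_{\mathcal G}\zeta^3\frac{f^2}{|x|}\le C\int_{\{u>0\}}\zeta^3f\,\mathcal Q(\xi_u)+C\int f^3|\nabla\zeta|^2 .
\end{equation}
The constant here does not depend on $\delta$. So for small $\eps$ the last term of \eqref{nc1} can be absorbed, and $\int\zeta^3f^3|x|^{-2}\le C_\delta\int f^3|\nabla\zeta|^2$. This proves (a) and (b).
\end{proof}

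\section{The linearized problem}\label{S lin}

Let $\ba=D^2G(\nabla W)$. This matrix is homogeneous of degree $0$, has no entries mixing $x$ and $y$, and satisfies $\ba\nabla W=V$. By Lemma \ref{l cone}, $V\cdot\nabla s=-\alpha_0/\rho$ on $\partial\Omega_0$. So the linearization of \eqref{EL} at $W$ is
\begin{equation}\label{jac}
 \dv(\ba\nabla f)=0\ \text{ in }\Omega_0\times\R,\qquad
 \mathcal Bf:=V\cdot\nabla f+\frac{\alpha_0}\rho f=0\ \text{ on }\partial\Omega_0\times\R .
\end{equation}
A \emph{Jacobi field} is a solution that is smooth up to the boundary away from the axis. Integrals of Jacobi fields are taken over $\Omega_0\times\R$, or over $\Omega_0$ for functions of $x$ alone.

By \eqref{minor}, $\ba\xi\cdot\xi\ge\mathcal Q(\xi)$. Integrating $\dv(\phi^2Z)$ over $\Omega_0$ and using \eqref{Z}, we get, for compactly supported Lipschitz $\phi$,
\[
 \int\frac{\phi^2}{|x|^2}+\int_{\partial\Omega_0}\frac{\phi^2}{|x|}\le C\int\ba\nabla\phi\cdot\nabla\phi ,
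\]
with an absolute constant. Since $\alpha_0\le\eps$, for small $\eps$ the cone is strictly stable:
\begin{equation}\label{stab}
 \int\ba\nabla\phi\cdot\nabla\phi-\int_{\partial\Omega_0}\frac{\alpha_0\,\phi^2}{\rho|\nabla W|}\ \ge\ c_\delta\int\Big(|\nabla\phi|^2+\frac{\phi^2}{|x|^2}\Big).
\end{equation}
This holds in $\R^3$ and in $\R^4$. We now fix $\eps$ and $\delta$ so that Proposition \ref{p nc} and \eqref{stab} hold, and let all constants depend on them. A function is called \emph{symmetric} if it depends on $x$ only through $\rho$ and $|z|$.

\begin{lemma}\label{l psi}
There is a symmetric Jacobi field $\psi(x)$, positive on $\overline{\Omega_0}\setminus\{0\}$ and homogeneous of degree $-\gamma$, with $0<\gamma<1/2$.
\end{lemma}

\begin{proof}
No nonzero $\phi(x)\ge0$, homogeneous of degree $-1/2$, satisfies $\dv(\ba\nabla\phi)\ge0$ and $\phi\,\mathcal B\phi\ge0$. Indeed, insert $\phi\zeta$ in \eqref{stab}, where $\zeta$ is a standard cutoff equal to $1$ on $\{1\le|x|\le R\}$. The left side is at most $\int\phi^2\ba\nabla\zeta\cdot\nabla\zeta\le C$, while the right side is at least $c\log R$.

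For $0\le\gamma\le\frac12$, let $\psi_\gamma=\rho^{-\gamma}g_\gamma(t)$ be the even solution of the interior equation with $g_\gamma(0)=1$. Then $g_0=1$. If some $g_\gamma$ had a first zero $t_1\le t_0$, then $\psi_\gamma^{1/(2\gamma)}\chi_{\{|t|<t_1\}}$ would be such a $\phi$. So all $g_\gamma$ are positive. For the same reason $\mathcal B\psi_{1/2}<0$. Since $\mathcal B\psi_0>0$, we have $\mathcal B\psi_\gamma=0$ for some $\gamma$ in between.
\end{proof}

\begin{theorem}\label{t liou}
Let $f$ be a symmetric Jacobi field with $\partial_yf\ge0$ and $\int_{B_R}|f|^3|x|^{-2}\le CR^5$ for $R\ge1$. Then $f=(c_1y+c_0)\psi$ for some constants $c_1\ge0$ and $c_0$.
\end{theorem}

\begin{proof}
By H\"older's inequality, $\int_{B_R}f^2|x|^{-2}\le CR^4$. This integrability allows us to cut off near the axis, so \eqref{stab} gives
\[
 \int_{B_R}\Big(|\nabla f|^2+\frac{f^2}{|x|^2}\Big)\le\frac C{R^2}\int_{B_{2R}}f^2 .
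\]
Applying this also to difference quotients in $y$, we obtain
\[
 \int_{B_R}\frac{(\partial_yf)^2}{|x|^2}\le\frac C{R^2}\int_{B_{6R}}\frac{f^2}{|x|^2}.
\]
After three steps, $\partial_y^3f=0$. Monotonicity then gives $f=yf_1(x)+f_0(x)$. Both $f_0$ and $f_1$ are symmetric Jacobi fields. By local elliptic estimates, each satisfies
\begin{equation}\label{growth}
 |g|+|x||\nabla g|\le C\max(|x|^{-1/2},|x|).
\end{equation}
It remains to show that a symmetric Jacobi field $g(x)$ satisfying \eqref{growth} is a multiple of $\psi$.

We work in the sector $\{0<t<t_0\}$ of the $(\rho,z)$ plane. There the field $\rho\psi^2\ba\nabla(g/\psi)$ is divergence free and tangent to both sides. Let $k$ be its stream function. Since $\gamma<\frac12$, \eqref{growth} shows that $k$ is continuous at the vertex. We may thus assume that $k=0$ on both sides. Moreover $|\nabla k|\le C|x|^{1-\gamma}$ for large $|x|$. Finally, $k$ solves an elliptic equation in divergence form whose coefficients are homogeneous and smooth away from the vertex.

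The function $W$ solves the interior equation in \eqref{jac}. So the same construction applied to $q=W/\psi$ gives a solution $k_0$ of the same equation as $k$. It is homogeneous of degree $2-\gamma$ and vanishes on $\{t=0\}$. We claim that $k_0\ne0$ for $0<t\le t_0$. On $\{t=t_0\}$ this holds because the conormal derivative of $q$ is nonzero. If $k_0$ vanished on a ray $\{t=t_1\}$ with $0<t_1<t_0$, then $q$ would solve a homogeneous Neumann problem in $\{0<t<t_1\}$. Testing with $(1-q)^+$, which has bounded support, would give $\nabla q=0$ near the vertex, which is false. So we may assume that $k_0>0$ for $0<t\le t_0$.

By the Hopf lemma, $k/k_0$ extends continuously to $\{t=0\}$ and is bounded for large $|x|$. Let $\lambda$ be its upper limit at infinity, and suppose $\lambda>0$. By the maximum principle, $k\le\lambda k_0$ everywhere. A suitable limit $k_\infty$ of the functions $R^{\gamma-2}k(R\,\cdot)$ is then a solution for which $k_\infty/k_0$ attains its maximum $\lambda$ at a point with $|x|=1$ and $0\le t<t_0$. The strong maximum principle or the Hopf lemma gives $k_\infty=\lambda k_0$. This is impossible, since $k_\infty=0$ on $\{t=t_0\}$. Thus $\lambda\le0$, and $k\le0$. Similarly $k\ge0$. Hence $g/\psi$ is constant.
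\end{proof}

We pass to the nonlinear consequence. Let $\mathscr C$ be the class of symmetric minimizers that are nonincreasing in $|z|$ and nondecreasing in $y$. Define the excess $E=E_++E_-$ by
\[
 E_\pm(u;\lambda)=\Big(\lambda^{-2}\int_{B_\lambda}\frac{f_\pm^3}{|x|^2}\Big)^{1/3}.
\]
The ratio $E_\pm(u;\lambda)/\lambda$ is invariant under the natural rescaling, and it is continuous under the convergence in (M2). Extend $\psi$ to $K$ as a positive, continuous, homogeneous function.

\begin{lemma}\label{l lin}
Let $u_j\in\mathscr C$ be minimizers in $B_{\Lambda_j}$, with $\Lambda_j\to\infty$. Suppose that $\eta_j\to0$, that $E(u_j;1)\ge\eta_j/2>0$, and that $E(u_j;\lambda)\le2\eta_j\lambda$ for $1\le\lambda\le\Lambda_j$. Then there is $(c_0,c_1)\ne(0,0)$, with $c_1\ge0$, such that along a subsequence
\begin{equation}\label{exp}
 u_j=\big(\tW+\eta_j(c_1y+c_0)\psi+o(\eta_j)\big)^+\quad\text{locally uniformly away from the axis},
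\end{equation}
and
\begin{equation}\label{fatou}
 |c_0|\lambda^{-\gamma}+c_1\lambda^{1-\gamma}\le C\liminf_j E(u_j;\lambda)/\eta_j\qquad\text{for all }\lambda>0 .
\end{equation}
\end{lemma}

\begin{proof}
By (M1) and (M2), $u_j\to W$ locally uniformly. By Proposition \ref{p flat}, away from the axis the convergence is smooth up to the free boundary. In the interior, $u_j-W$ solves a linear elliptic equation. Near the free boundary, the difference of the hodograph transforms solves a linear oblique derivative problem. In both cases the coefficients converge smoothly, and the $L^3$ norm of the solution is $O(\eta_j)$. By linear estimates, a subsequence satisfies $u_j=(\tW+\eta_jf+o(\eta_j))^+$ away from the axis, where $f$ is a continuous extension of a Jacobi field. Fatou's lemma and Theorem \ref{t liou} give \eqref{exp} and \eqref{fatou}.

By Proposition \ref{p nc}(a), for every $\theta>0$,
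\[
 c\,\eta_j^3\le\int_{B_2}(f_+^3+f_-^3)\le C\theta^2\eta_j^3+\int_{B_2\cap\{|x|>\theta\}}(f_+^3+f_-^3).
\]
Taking $\theta$ small shows that $f\not\equiv0$.
\end{proof}

\begin{corollary}\label{c gap}
There are $\eta_0>0$ and $\Lambda>1$ with the following property. Let $u\in\mathscr C$ be a minimizer in $B_{\Lambda r}$ and let $0<\eta\le\eta_0$. If $E(u;\lambda)\le2\eta\lambda$ for $r/\Lambda\le\lambda\le\Lambda r$, then $E(u;r)<\eta r/2$.
\end{corollary}

\begin{proof}
Otherwise Lemma \ref{l lin} gives $(c_0,c_1)\neq(0,0)$ with $|c_0|\lambda^{-\gamma}+c_1\lambda^{1-\gamma}\le C\lambda$ for all $\lambda>0$. This fails as $\lambda\to0$.
\end{proof}

\section{An entire free boundary graph in dimension four}\label{S graph}

We first produce strictly monotone minimizers that pass slowly from one side of $W$ to the other.

\begin{lemma}\label{l approx}
There are $r_0,\sigma_0>0$, numbers $\tau_j\downarrow0$, and uniformly bounded minimizers $u_j\in\mathscr C$ in $\{|x|<r_0,\ |\tau_jy|<\sigma_0\}$ with the following properties.
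\begin{itemize}
\item[(i)] Each $u_j$ is nondecreasing in an open cone of directions.
\item[(ii)] Let $\tau_jy_j\to\sigma$, with $|\sigma|<\sigma_0$, and let $U$ be a limit of $u_j(\cdot,y_j+\cdot)$. Then $U=W$ if $\sigma=0$, $U>0$ on the axis if $\sigma>0$, and $U=0$ near the axis if $\sigma<0$.
\end{itemize}
\end{lemma}

\begin{proof}
Consider the obstacles
\[
 g^\pm(x,\sigma)=\big(\tW(x)+2\sigma\pm(1-\rho-|\sigma|)^+\big)^+ .
\]
They agree outside a set $B\times(-1,1)$, where $B\subset\R^3$ is a ball. They are symmetric and nonincreasing in $|z|$, and
\begin{equation}\label{conemon}
 g^\pm(x+h,\sigma')\le g^\pm(x,\sigma)\qquad\text{if }|h|\le c(\sigma-\sigma').
\end{equation}

\emph{The problem in $\R^3$.} Let $\mathfrak e(\sigma)$ be the minimum of $\F(\cdot;B)$ among functions between $g^\pm(\cdot,\sigma)$, and let $W_\sigma$ denote any minimizer. By Proposition \ref{p nc}(b), $W_0=W$. This uniqueness, \eqref{lattice} and \eqref{conemon} give
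\begin{equation}\label{order}
 W_\sigma\ge W(\cdot+h)\ \text{ if }|h|\le c\sigma,\qquad W_\sigma\le W(\cdot+h)\ \text{ if }|h|\le-c\sigma .
\end{equation}
Let $T_{\sigma'}$ denote truncation between $g^\pm(\cdot,\sigma')$. As $\sigma'\to\sigma$, we have $T_{\sigma'}W_\sigma\to W_\sigma$ in $H^1(B)$. Also, the measure of $\{g^-(\cdot,\sigma')>0\}\setminus\{W_\sigma>0\}$ tends to $0$. Hence
\begin{equation}\label{trunc}
 \limsup_{\sigma'\to\sigma}\F(T_{\sigma'}W_\sigma;B)\le\mathfrak e(\sigma).
\end{equation}
Together with lower semicontinuity, this shows that $\mathfrak e$ is continuous, and that $W_\sigma\to W$ in $L^2(B)$ as $\sigma\to0$.

\emph{The problem in $\R^4$.} For $\tau>0$, minimize $\F$ among functions between $g^\pm(x,\tau y)$. The set of minimizers is compact in $L^2_{\rm loc}$ and closed under maxima, so it has a largest element $u_\tau$, which is symmetric. By \eqref{lattice} and \eqref{conemon}, $u_\tau$ is nondecreasing in the directions $(h,1)$ with $|h|\le c\tau$. Polarization with respect to a hyperplane $\{z=\text{const}\}$, with the larger value placed on the side of $\{z=0\}$, preserves the energy and the constraints. By maximality, $u_\tau$ is therefore nonincreasing in $|z|$.

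The function $v_\tau(x,\sigma)=u_\tau(x,\sigma/\tau)$ minimizes
\[
 \int_{B\times(-1,1)}G(\nabla_xv,\tau\partial_\sigma v)+\tfrac12\chi_{\{v>0\}}
\]
between the fixed obstacles $g^\pm$. This energy is at least $\int_{-1}^1\F(v(\cdot,\sigma);B)\,d\sigma$, and for fixed $v\in H^1$ it converges to that integral as $\tau\to0$. By \eqref{trunc} there are admissible $v\in H^1$ for which the integral is arbitrarily close to $\int\mathfrak e$. To build one, use a single $W_\sigma$ on each interval of a fine partition, interpolate linearly on much shorter intervals, and truncate. Consequently, along a sequence $\tau_j\to0$,
\[
 \F(v_{\tau_j}(\cdot,\sigma);B)\to\mathfrak e(\sigma)\qquad\text{for a.e. }\sigma .
\]
For such $\sigma$, every limit point of $v_{\tau_j}(\cdot,\sigma)$ is a minimizer $W_\sigma$. Put $u_j=u_{\tau_j}$.

For $|x|$ and $|\sigma|$ small, $g^-=0$ and $g^+\ge\frac12$, so $u_j$ is $G$-subharmonic there. Choose $r_0$ small and then $\sigma_0$ small. The local maximum principle, the monotonicity in $y$ and the convergence $W_\sigma\to W$ give $u_j\le\frac14$ in $\{|x|<r_0,\ |\tau_jy|<\sigma_0\}$ for large $j$. Competitors can be truncated at $\frac12$, so $u_j$ is an unconstrained minimizer in this set. Finally, by monotonicity, the limit $U$ in (ii) lies between minimizers $W_{\sigma'}$ and $W_{\sigma''}$, for almost all $\sigma'<\sigma<\sigma''$. Thus (ii) follows from \eqref{order} and from $W_\sigma\to W$.
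\end{proof}

\begin{theorem}\label{t ex}
For the kernel \eqref{kernel} on $\R^4$, with $\delta$ small, there is a global minimizer $U$ with
\[
 \Omega(U)=\{y>g(x)\},\qquad g\in C^\infty(\R^3),\qquad \partial_yU>0\ \text{ in }\overline{\Omega(U)},
\]
such that $U(R\,\cdot)/R\to W$ as $R\to\infty$. In particular, $g$ is not affine.
\end{theorem}

\begin{proof}
Fix $0<\eta\le\eta_0/2$ so small that $E(v;1)>2\eta$ whenever $v$ is a constant or a half-space solution.

\medskip\noindent\emph{Step 1: choice of center and scale.}
Let $u_j$ be as in Lemma \ref{l approx}, and let $r_1=r_0/2$. For $|\tau_jy|\le\sigma_0/2$ and $0<r\le r_1$, put
\[
 M_\pm(y,r)=\max_{r\le\lambda\le r_1}\frac{E_\pm(u_j(\cdot,y+\cdot);\lambda)}\lambda,\qquad
 M(r)=\min_y\max\{M_+(y,r),M_-(y,r)\}.
\]
These functions are continuous and nonincreasing in $r$. Moreover, $M_+$ is nondecreasing in $y$ and $M_-$ is nonincreasing in $y$.

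For fixed $r$, (ii) shows that $M(r)\to0$ as $j\to\infty$. For fixed $j$, we have $M(r)>\eta$ when $r$ is small. Otherwise a blow-up would be a global minimizer with $E(\cdot;1)\le2\eta$ that is monotone in an open cone, by (i). By Theorem \ref{t mono} it would be a constant or a half-space solution, contrary to the choice of $\eta$. So there are $r_j\to0$ with $M(r_j)=\eta$.

The centers that attain $M(r_j)$ form a compact interval. For any choice $y_j$ of such centers, a limit of $u_j(\cdot,y_j+\cdot)$ has excess at most $2\eta\lambda$ for all $\lambda\le r_1$. So it is neither positive on the axis nor zero near it. By (ii), $\tau_jy_j\to0$ and the limit is $W$. In particular, for large $j$ the interval lies in the interior of the allowed range. Hence $M_+=\eta$ at its right end and $M_-=\eta$ at its left end, and one of these equalities holds at each of its points. By connectedness, we can choose $y_j$ with
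\[
 M_+(y_j,r_j)=M_-(y_j,r_j)=\eta .
\]
Let the two maxima be attained at the scales $\lambda_j^\pm\ge r_j$. These scales tend to $0$, because the limit is $W$. Corollary \ref{c gap} then gives $\lambda_j^\pm\le\Lambda r_j$.

The functions $u_j(r_jx,y_j+r_jy)/r_j$ therefore subconverge to a global minimizer $U\in\mathscr C$. Writing $E_\pm(R)=E_\pm(U;R)$, we have
\[
 E(R)\le2\eta R\ \text{ for }R\ge1,\qquad E_+(R)>0\ \text{ and }\ E_-(R)>0\ \text{ for }R\ge\Lambda .
\]
If $\eta'=\limsup_{R\to\infty}E(R)/R$ were positive, Corollary \ref{c gap} with $\eta'$ in place of $\eta$ would be violated at some large scale. Hence $E(R)=o(R)$, and $U(R\,\cdot)/R\to W$.

\medskip\noindent\emph{Step 2: $E$ is unbounded.}
Suppose it is bounded. Then $P=E\,(E_+E_-)^{1/10}R^{-1/4}$ is positive for $R\ge\Lambda$ and tends to $0$. So there are $R_j\to\infty$ with $P(\lambda R_j)\le P(R_j)$ for all $\lambda\ge1$. By definition, $E_\pm(\lambda R)\ge\lambda^{-2/3}E_\pm(R)$. It follows that
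\[
 E(\lambda R_j)\le\lambda^{23/60}E(R_j)\quad(\lambda\ge1),\qquad E_\pm(2R_j)\le CE_\pm(R_j).
\]
Apply Lemma \ref{l lin} to $U(R_j\,\cdot)/R_j$, with $\eta_j=E(R_j)/R_j$. Since $23/60<1-\gamma$, \eqref{fatou} gives $c_1=0$. Suppose $c_0>0$. Then for every $\theta>0$ and all large $j$, \eqref{exp} shows that $f_-=0$ in $B_{2R_j}\cap\{|x|>\theta R_j\}$. By Proposition \ref{p nc}(a),
\[
 E_-(R_j)^3\le C\theta^2E_-(2R_j)^3\le C\theta^2E_-(R_j)^3 .
\]
This is a contradiction for small $\theta$. If $c_0<0$, argue in the same way with $f_+$.

\medskip\noindent\emph{Step 3: every vertical line crosses the free boundary.}
Let $R_j$ maximize $E(R)/(1+R/j)$ over $R\ge1$. By Steps 1 and 2 the maximum exists, and $R_j$ and $E(R_j)$ tend to infinity. Moreover
\[
 E(\lambda R_j)\le\max(1,\lambda)E(R_j)\qquad\text{whenever }\lambda R_j\ge1 .
\]
Apply Lemma \ref{l lin} again. Letting $\lambda\to0$ in \eqref{fatou} gives $c_0=0$, so $c_1>0$. Thus, on $\{|x|=R_j\}$,
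\begin{equation}\label{far}
 U(x,R_j)\ge\big(\tW+cE(R_j)\big)^+,\qquad U(x,-R_j)\le\big(\tW-cE(R_j)\big)^+ .
\end{equation}
Let $U^\pm=\lim_{y\to\pm\infty}U(\cdot,y)$. The function $U^-$ is a global minimizer independent of $y$, hence a global minimizer in $\R^3$. For fixed $h\in\R^3$ and large $j$, \eqref{far} gives $U^-\le W(\cdot+h)$ on $\partial B_{R_j}$. By \eqref{lattice} and Proposition \ref{p nc}(b), the same inequality holds inside. As $h$ is arbitrary, $U^-\equiv0$.

If $U^+$ were finite at one point, it would be finite everywhere, since $U$ is Lipschitz. The same argument would then give $U^+\ge W(\cdot+h)$ for all $h$, which is absurd. So $U^+\equiv\infty$. By (M1), over any bounded set of $x$, the function $U$ vanishes for very negative $y$ and is positive for large $y$. In particular $\Omega(U)$ is connected.

\medskip\noindent\emph{Step 4: smoothness.}
At a free boundary point with $x'\ne0$, blow-ups are invariant in the angular direction and monotone in $y$. At a point with $x'=0$ and $z\ne0$, they are monotone in $z$ and in $y$. By Theorem \ref{t mono}, all free boundary points off the axis are regular.

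The function $\partial_yU\ge0$ is a weak solution of a uniformly elliptic equation in $\Omega(U)$, and it is not identically zero. So it is positive there. By the Hopf lemma, as in the proof of Theorem \ref{t mono}, it is also positive at every regular point.

Let $\mathcal D=\{|x|<1,\ |y|<T\}$, with $T$ so large that $U=0$ near the bottom and $U>0$ on the top. All points of $\Gamma(U)\cap\partial\mathcal D$ are regular. So for $e$ close to $e_4$ and small $\tau>0$, the function $U^\tau=U(\cdot+\tau e)$ satisfies $U^\tau\ge U$ near $\partial\mathcal D$. Let $w=\max(U,U^\tau)$ in $\mathcal D$ and $w=U^\tau$ outside. By \eqref{lattice}, $w$ is a global minimizer.

In the connected set $\Omega(U^\tau)$, the difference $w-U^\tau\ge0$ solves a uniformly elliptic equation and vanishes on an open subset. So it vanishes in all of $\Omega(U^\tau)$. Any other component of $\Omega(w)$ would be bounded, which the maximum principle forbids. Hence $U\le U^\tau$ in $\mathcal D$. Thus $U$ is monotone in an open cone of directions in $\mathcal D$, and Corollary \ref{c local} shows that the free boundary points on the axis are regular as well.

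So $\Gamma(U)$ is smooth and $\partial_yU>0$ on it. By Step 3 it is the graph of a smooth function on $\R^3$.
\end{proof}

\begin{remark}
For $n>4$, use the kernel \eqref{kernel} on $\R^n$ and extend $U$ as a function independent of the new variables. It remains a global minimizer, and its free boundary is an entire graph in the direction $e_4$. It is monotone in $n-3$ independent directions. So the number $n-2$ in Theorem \ref{t mono} cannot be lowered. The extension of $W$ shows the same for Corollary \ref{c local}.
\end{remark}

\end{document}
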